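\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sq}[2]{\mathcal{Q}(#1,#2)}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title{Random groups in the square model:\\ from cube complexes to property (T) at density $3/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the threshold for property (T) in the square model of random groups. For $d>3/8$ a random group has property (T) with overwhelming probability, while for $d<3/8$ it acts properly and cocompactly on a CAT(0) cube complex. Property (T) was previously known to hold for $d>5/12$ and to fail for $d<3/8$. The first result comes from a spectral criterion applied to pairs of relators with two letters in common. For the second we enclose each geodesic segment in a small subcomplex to which walls cannot return, and reroute the walls inside it.
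\end{abstract}

\section{Introduction}

This paper concerns two opposite kinds of behaviour of an infinite group, property (T) and cubulation, and the point at which a random group passes from one to the other.

A random group is given by a presentation whose relators are drawn at random. Their number is governed by a parameter $d$, the {\it density}, and one asks which properties hold with probability tending to $1$ as the presentation grows. In Gromov's original model \cite{gromov} the generators are fixed and the relators become long. In \.Zuk's {\it triangular model} \cite{zuk} the relators have length $3$ and the number of generators grows. The {\it square model}, introduced by Odrzyg\'o\'zd\'z \cite{odr16}, does the same with relators of length $4$. In all three the group is infinite and hyperbolic for $d<\frac12$. We refer to \cite{ollivier} for a survey.

A countable group has {\it property (T)} if each of its isometric actions on a Hilbert space has a fixed point. A group is {\it cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. A cubulated group acts properly on a Hilbert space, so an infinite group cannot have both properties. Cubulated hyperbolic groups are virtually special by Agol's theorem \cite{agol}, and hence linear over $\mathbb{Z}$ and residually finite \cite{haglund}.

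\.Zuk's spectral criterion gives property (T) for $d>\frac13$ in the triangular model. Kotowski and Kotowski \cite{kk} completed the proof and carried the result over to Gromov's model. There the threshold is now known to be $\frac14$, by work of Ashcroft \cite{ashcroft} and Oppenheim \cite{oppenheim}, and the groups are cubulated for $d<\frac16$ \cite{ow}.

In the square model the threshold has remained unknown. Odrzyg\'o\'zd\'z showed that property (T) fails for $d<\frac13$ \cite{odr16} and later for $d<\frac38$ \cite{odr25}. Orlef and Odrzyg\'o\'zd\'z \cite{oo} recently proved that it holds for $d>\frac5{12}$. Our first theorem closes this gap.

\begin{theoremalph}\label{thA}
For $d>\frac38$, a random group in the square model $\Sq nd$ has property \emph{(T)} with overwhelming probability.
\end{theoremalph}

Cubulation was proved for $d<\frac3{10}$ in \cite{odr18}, and the range $d<\frac13$ is treated in Duong's thesis \cite{duong}. We know of no cubulation result above $\frac13$. Our second theorem shows that cubulation persists until property (T) appears.

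\begin{theoremalph}\label{thB}
For $d<\frac38$, a random group in the square model $\Sq nd$ is cubulated with overwhelming probability. In particular it is virtually special, linear and residually finite.
\end{theoremalph}

The proof of Theorem \ref{thA} takes its strategy from \cite{kk}. Since property (T) passes to quotients, one may discard relators until the remaining ones define an almost regular random graph, and then use its spectral gap. As in \cite{kk}, we keep only positive words so that cancellation plays no role. What is new is the structure we keep. Single squares cannot suffice, because the link of a square presentation is a good expander already for $d>\frac14$. We keep pairs of squares which share two consecutive sides. Such a pair spans a complete bipartite graph $K_{2,3}$, and $K_{2,3}$ cannot be placed in a Hilbert space with all sides of equal length and all corners right angles. The number of these pairs overtakes the number of generators exactly at $d=\frac38$.

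The paper is organized as follows. Section \ref{s2} contains the definitions, the spectral criterion and an outline of both proofs. Theorem \ref{thA} is proved in Section \ref{s3} and Theorem \ref{thB} in Section \ref{s4}. These two sections are independent of each other.

\section{Preliminary notions}\label{s2}

\subsection{The square model}

Let $S$ be a set of $n$ generators and let $S^{\pm}=S\cup S^{-1}$ be the set of $2n$ letters. A word is {\bf positive} if all its letters are in $S$.

\begin{definition}
Fix $d\in(0,1)$. A group in the {\bf square model} $\Sq nd$ is $\Gamma=\langle S\mid \mathcal R\rangle$, where $\mathcal R$ is a list of $\lfloor(2n-1)^{4d}\rfloor$ independent, uniformly random, cyclically reduced words of length $4$. An event holds {\bf with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $n\to\infty$.
\end{definition}

For $d<\frac12$ the list has no repetitions w.o.p., so one may equally choose a random set of relators.

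The {\bf Cayley complex} $X$ has vertex set $\Gamma$, an edge labelled $s$ from $g$ to $gs$ for all $g\in\Gamma$ and $s\in S$, and a square for each $g\in\Gamma$ and each relator. It is simply connected and $\Gamma$ permutes its cells freely. Distances are measured in the $1$-skeleton, and when we speak of the distance from an edge we mean the distance from its midpoint.

A {\bf slot} is a pair $(r,j)$, where $r$ is a member of the list $\mathcal R$ and $j\in\mathbb Z/4$. It is a slot {\bf of $s$} if the $j$-th letter of $r$ is $s^{\pm1}$. If $e$ is an edge labelled $s$, then the occurrences of $e$ as a side of a square correspond bijectively to the slots of $s$.

\begin{theorem}[{\cite[Section 3]{odr16}}]\label{iso}
Let $d<\frac12$ and $\eta>0$. Then w.o.p. every reduced van Kampen diagram $D$ with $|D|$ faces satisfies $|\partial D|\ge 4(1-2d-\eta)|D|$.
\end{theorem}

It follows that geodesic triangles in $X$ are $\delta$-slim, with $\delta$ depending only on $d$ \cite[III.H.2]{bh}.

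A sequence of points $(p_i)$ is a {\bf $(\lambda,c)$-quasigeodesic} if
\[
\lambda^{-1}|i-j|-c\le\dist(p_i,p_j)\le\lambda|i-j|+c
\]
for all $i,j$. It is a {\bf $T$-local} one if this holds whenever $|i-j|\le T$. We use two standard facts \cite[Chapter 3]{cdp}, in which $R,T,\lambda',c'$ depend only on $\delta,\lambda,c$.
\begin{itemize}
\item ({\it Stability.}) A geodesic joining the ends of a $(\lambda,c)$-quasigeodesic lies in its $R$-neighbourhood.
\item ({\it Local-to-global.}) Every $T$-local $(\lambda,c)$-quasigeodesic is a $(\lambda',c')$-quasigeodesic.
\end{itemize}

\subsection{Property (T) and walls}

The following theorem of Shalom is usually stated as the nonvanishing of reduced first cohomology. The form below is obtained by projecting a cocycle onto the orthogonal complement of the coboundaries.

\begin{theorem}[{\cite[Theorem 6.1]{shalom}}]\label{harmonic}
Suppose that a group $\Gamma$ generated by a finite set $S$ does not have property \emph{(T)}. Then $\Gamma$ acts by affine isometries on a real Hilbert space in such a way that $b(g)=g\cdot0$ is not identically zero and $\sum_{s\in S^\pm}b(s)=0$.
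\end{theorem}

A {\bf wall} is a partition of the vertices of $X$ into two nonempty sets. It {\bf cuts} an edge if it separates its endpoints. Walls produce cube complexes by Sageev's construction.

\begin{theorem}[\cite{sageev}; see also \cite{hw}]\label{sageev}
Let $\Gamma$ be hyperbolic and consider a $\Gamma$-invariant family of walls with finitely many orbits. Suppose that:
\begin{enumerate}[a)]
\item the stabilizer of each wall is quasiconvex and has finitely many orbits on the set of edges cut by the wall;
\item the number of walls separating two vertices tends to infinity with their distance.
\end{enumerate}
Then $\Gamma$ is cubulated.
\end{theorem}

\subsection{Spectral criterion for property (T)}

We now replace the triangles in \.Zuk's criterion by copies of $K_{2,3}$.

\begin{definition}
A {\bf theta} in a group generated by $S$ is a sequence of six letters $x_1,y_1,x_2,y_2,x_3,y_3\in S^\pm$ such that $x_1y_1=x_2y_2=x_3y_3$ in the group. The {\bf link} $L(\Theta)$ of a finite family $\Theta$ of thetas is a weighted graph with vertex set $S^\pm$. Each theta contributes
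\begin{itemize}
\item the edges $(x_i,x_j)$ and $(y_i^{-1},y_j^{-1})$ for $i<j$, each with weight $2$;
\item the edges $(x_i^{-1},y_i)$ for $i=1,2,3$, each with weight $3$.
\end{itemize}
\end{definition}

Loops and multiple edges are allowed. The degree $\deg(s)$ is the total weight of the edges at $s$, a loop being counted twice. Writing $w$ for the weight of an edge $(s,t)$, we put
\[
Q(f)=\sum_{(s,t)}w\,|f(s)-f(t)|^2,\qquad
\lambda_1=\min\Big\{Q(f):\ \sum_s f(s)=0,\ \sum_s f(s)^2=1\Big\}.
\]
Thus $\lambda_1$ is the spectral gap of the unnormalized Laplacian of $L(\Theta)$.

\begin{theorem}\label{criterion}
Let $\Theta$ be a finite family of thetas in $\Gamma$. If $\lambda_1>\frac67\max_s\deg(s)$, then $\Gamma$ has property \emph{(T)}.
\end{theorem}

\begin{proof}
Suppose not, and take $b$ from Theorem \ref{harmonic}. Applying the definition of $\lambda_1$ to each coordinate of $b$, we get
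\begin{equation}\label{lower}
Q(b)\ge\lambda_1\sum_{s\in S^\pm}\norm{b(s)}^2 .
\end{equation}
Consider one theta. Put $o=0$, $m_i=b(x_i)$ and $p=b(x_iy_i)$; the point $p$ does not depend on $i$. Let
\[
A=\sum_{i=1}^3\big(\norm{o-m_i}^2+\norm{p-m_i}^2\big).
\]
The action is isometric, so
\[
\norm{b(x_i)-b(x_j)}=\norm{b(y_i^{-1})-b(y_j^{-1})}=\norm{m_i-m_j},\qquad
\norm{b(x_i^{-1})-b(y_i)}=\norm{o-p}.
\]
The contribution of our theta to $Q(b)$ is therefore
\[
4\sum_{i<j}\norm{m_i-m_j}^2+9\norm{o-p}^2=6A-\norm{3o+3p-2m_1-2m_2-2m_3}^2\le 6A,
\]
where the equality is checked by expanding the squares.

The theta adds $4$ to the degrees of $x_i$ and $y_i^{-1}$, and $3$ to the degrees of $x_i^{-1}$ and $y_i$. Since $\norm{b(x_i^{\pm1})}=\norm{o-m_i}$ and $\norm{b(y_i^{\pm1})}=\norm{p-m_i}$, it contributes exactly $7A$ to $\sum_s\deg(s)\norm{b(s)}^2$. Summing over $\Theta$ gives
\[
Q(b)\le\tfrac67\max_s\deg(s)\sum_{s\in S^\pm}\norm{b(s)}^2 .
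\]
This contradicts (\ref{lower}), as $b$ does not vanish on all the generators.
\end{proof}

The inequality for five points used here is one of the classical inequalities of negative type. Testing the spectral gap of an auxiliary graph against a harmonic cocycle is also the method of \cite{oppenheim}, where it is applied to quadrilaterals.

\subsection{Proofs of the main theorems -- outline}

Two relators $abuv$ and $abu'v'$ give the theta $ab=v^{-1}u^{-1}=v'^{-1}u'^{-1}$. There are about $n^{8d-2}$ such pairs, which for $d>\frac38$ is much more than $n\log n$. We select a family of them which is independent, and show that its link is almost regular with an almost optimal spectral gap. This gives Theorem \ref{thA}.

For Theorem \ref{thB} we start from the walls of \cite{ow,odr16}, which cross each square from one side to the opposite side. They are not enough by themselves. In a theta they fail to separate two of the three middle vertices, and a geodesic may pass through many thetas in succession. So the walls must be rerouted, an idea which goes back to Mackay and Przytycki \cite{mp} and is used in \cite{odr25}.

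Instead of classifying the places where a wall comes back, we remove them all at once. We enclose a geodesic segment in a subcomplex $Y$ which minimizes a weighted difference between the numbers of edges and squares. This is an analogue of the closure operation in Hrushovski's constructions \cite{hrushovski}. A wall which left $Y$ and returned would decrease this quantity. We may therefore cut $Y$ in any way we like and continue straight outside it. Finally we make the resulting wall periodic, by splicing the cuts into finite graphs of large girth.

\section{Proof of Theorem \ref{thA} -- densities above $3/8$}\label{s3}

\subsection{Sums of random matrices}

The spectral estimate will come from the matrix Chernoff bound.

\begin{theorem}[{\cite[Theorem 1.1]{tropp}}]\label{chernoff}
Let $Z$ be a finite sum of independent random positive semidefinite $D\times D$ matrices, each of norm at most $R$. Let $\mu_-$ and $\mu_+$ be the least and the greatest eigenvalue of $\mathbb EZ$. Then for $0<\eta<1$
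\[
\mathbb P\big(\lambda_{\min}(Z)\le(1-\eta)\mu_-\big)\le De^{-\eta^2\mu_-/2R},\qquad
\mathbb P\big(\lambda_{\max}(Z)\ge(1+\eta)\mu_+\big)\le De^{-\eta^2\mu_+/3R}.
\]
\end{theorem}

To apply it we need the expected link of one theta. For $a,b,u,v,u',v'\in S$, consider the sequence
\begin{equation}\label{theta}
(x_1,y_1,x_2,y_2,x_3,y_3)=(a,\ b,\ v^{-1},\ u^{-1},\ v'^{-1},\ u'^{-1}).
\end{equation}

\begin{lemma}\label{expected}
Let $a,b,u,v,u',v'$ be independent and uniform in $S$. In the link of the single sequence \emph{(\ref{theta})}, every vertex has expected degree $21/n$. Moreover $\mathbb EQ(f)\ge\frac{21}n\sum_sf(s)^2$ whenever $\sum_sf(s)=0$.
\end{lemma}

\begin{proof}
The edges of weight $2$ are
\[
(a,v^{-1}),\ (a,v'^{-1}),\ (v^{-1},v'^{-1}),\ (b^{-1},u),\ (b^{-1},u'),\ (u,u'),
\]
and those of weight $3$ are $(a^{-1},b)$, $(v,u^{-1})$ and $(v',u'^{-1})$. The degrees add up to $21$ on $S$ and to $21$ on $S^{-1}$. By symmetry each vertex has expected degree $21/n$.

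Let $f$ have mean $m$ on $S$, and hence mean $-m$ on $S^{-1}$. Let $V_+$ and $V_-$ be its variances on these two sets. The two ends of each edge are independent, and the edges joining $S$ to $S^{-1}$ have total weight $17$. Hence
\[
\mathbb EQ(f)=21(V_++V_-)+17(2m)^2\ge21(V_++V_-+2m^2)=\frac{21}n\sum_sf(s)^2.\qedhere
\]
\end{proof}

\subsection{From the square model to independent thetas}

We prove a slightly stronger statement than Theorem \ref{thA}.

\begin{theorem}\label{strongA}
There is an absolute constant $C$ with the following property. A group with $n$ generators and $M\ge Cn^{3/2}\sqrt{\log n}$ independent, uniformly random, cyclically reduced relators of length $4$ has property \emph{(T)} w.o.p.
\end{theorem}

\begin{proof}
Regard the relators as the first $M$ terms of an infinite independent sequence. Let $P$ be an independent Poisson variable with mean $M/2$, so that $P\le M$ w.o.p. Keep only the positive words among the first $P$ terms, and let $\Gamma'$ be the group they present. W.o.p. our group is a quotient of $\Gamma'$, so it suffices to treat $\Gamma'$.

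Sort the kept words according to their first two letters $(a,b)\in S^2$. By the splitting property of the Poisson distribution, the $n^2$ resulting lists are independent. Their lengths are Poisson variables with a common mean $\mu$. Given the lengths, the last two letters of the words are independent and uniform in $S^2$. Every positive word is cyclically reduced and there are at most $16n^4$ words in all, so $\mu\ge M/(32n^2)$.

Let $\pi$ be the probability that a given list has at least two terms. Then $\pi\ge\frac16\min(\mu,1)^2$, so for large $n$
\begin{equation}\label{enough}
\pi n\ge\frac{C^2}{6\cdot32^2}\log n .
\end{equation}
From each list with at least two terms take the first two, $abuv$ and $abu'v'$, and form the sequence (\ref{theta}). It is a theta in $\Gamma'$. Let $\Theta$ be the family of these thetas.

The form $Q$ of $L(\Theta)$ is a sum of $n^2$ independent positive semidefinite forms, one for each $(a,b)$. Each has norm at most $42$, since the total weight of a theta is $21$. The expectation of $Q$ is $\pi n^2$ times the expectation in Lemma \ref{expected}. On functions with zero sum its least eigenvalue is therefore at least $21\pi n$. Similarly, each degree is a sum of independent variables with values in $[0,42]$ and has expectation $21\pi n$.

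Apply Theorem \ref{chernoff} with $\eta=\frac1{20}$ to the restriction of $Q$ to functions with zero sum, and to the diagonal matrix of degrees. With probability at least $1-4ne^{-c\pi n}$, for an absolute constant $c>0$, we obtain
\[
\lambda_1\ge\tfrac{19}{20}\cdot21\pi n,\qquad \max_s\deg(s)\le\tfrac{21}{20}\cdot21\pi n .
\]
By (\ref{enough}) this probability tends to $1$ if $C$ is large. Since $\frac{19}{21}>\frac67$, Theorem \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
For $d>\frac38$ we have $4d>\frac32$, so $\lfloor(2n-1)^{4d}\rfloor\ge Cn^{3/2}\sqrt{\log n}$ for large $n$.
\end{proof}

\section{Proof of Theorem \ref{thB} -- densities below $3/8$}\label{s4}

Throughout this section we fix $d<\frac38$ and numbers $\alpha,\beta$ with
\[
4d<\alpha<\beta<\tfrac32,
\]
and we put $\eps=\frac32-\beta$. We regard $\alpha$, $\beta$ and $\eps$ as functions of $d$.

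Since $4(1-2d)>1$, by Theorem \ref{iso} we may assume that every reduced diagram with at least one face has fewer faces than boundary edges. The $1$-skeleton of $X$ is bipartite, as the relators have even length. It has no cycle of length $2$, since such a cycle would bound a diagram with a single face. In particular the boundary of each square is embedded.

\subsection{Closed subcomplexes}

For a finite subcomplex $Y\subset X$, let $e(Y)$ and $f(Y)$ be the numbers of its edges and squares, and put
\[
E(Y)=e(Y)-(4-\beta)f(Y).
\]
The next lemma is a form of the nonplanar isoperimetric inequality of Odrzyg\'o\'zd\'z \cite{odr18,odr21}. We include the proof, which follows Ollivier's argument \cite{ollivier}.

\begin{lemma}\label{sparse}
For every $K$, w.o.p. each finite subcomplex $Y$ with $f(Y)\le K$ satisfies $e(Y)\ge(4-\alpha)f(Y)$, that is, $E(Y)\ge(\beta-\alpha)f(Y)$.
\end{lemma}

\begin{proof}
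Suppose that $Y$ violates the inequality. We may assume that it is a union of $k\le K$ squares. Record which of the $4k$ sides coincide, with which orientations, and which squares carry the same relator. The number of possible records does not depend on $n$, so it is enough to exclude each one.

Let $r_1,\dots,r_t$ be the members of $\mathcal R$ which occur, with multiplicities $m_1\ge\dots\ge m_t$. Give the $j$-th side of a square carrying $r_i$ the rank $(i,j)$, and order the ranks lexicographically. Different sides lying on the same edge have different ranks, because an edge and a slot determine the square. Call a side {\it late} if its edge also carries a side of smaller rank. There are $4k-e(Y)>\alpha k$ late sides.

Let $\kappa_i$ be the number of $j$ for which $(i,j)$ is the rank of some late side. Then $\sum_im_i(\kappa_i-\alpha)>0$. Since the $m_i$ are nonincreasing, summation by parts gives an $i$ with $\kappa_1+\dots+\kappa_i>\alpha i$.

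Each letter counted in this sum is determined by a letter of smaller rank. So a given $i$-tuple of distinct members of $\mathcal R$ is compatible with the record with probability $O(n^{-\alpha i})$. There are $O(n^{4di})$ such tuples, and $4d<\alpha$.
\end{proof}

A {\bf midline} of a square is a segment joining the midpoints of two opposite sides; we give it length $1$. The midlines divide every square into four {\bf quarters} and every edge into two {\bf half-edges}.

\begin{definition}\label{closeddef}
A subcomplex $Y$ is {\bf $\ell$-closed} if the following holds. Let $Z$ be a finite subgraph of $X$. Let $z$ be a closed path of length at most $\ell$, made of midlines and of half-edges of $Y\cup Z$. Then at most $2e(Z)/\eps$ midlines of squares not in $Y$ are traversed by $z$ an odd number of times.
\end{definition}

\begin{lemma}\label{hull}
For every $L$ there is $B=B(d,L)$ such that, for every $\ell$, the following holds w.o.p. The empty complex is $\ell$-closed, and each edge path of length $L$ lies in a connected $\ell$-closed subcomplex with at most $B$ edges.
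\end{lemma}

\begin{proof}
Put $B=L+4L/(\beta-\alpha)$ and $K=B+3\ell$, and assume the conclusion of Lemma \ref{sparse} for this $K$.

Given a path $\gamma$ of length $L$, choose $Y$ minimizing $E$ among the finite subcomplexes which contain $\gamma$ and have at most $K$ squares. Components not containing $\gamma$ have $E\ge0$ and can be removed, so we may take $Y$ connected. From $E(Y)\le E(\gamma)\le L$ we get $f(Y)\le L/(\beta-\alpha)$ and $e(Y)\le B$. Consequently
\begin{equation}\label{minimal}
E(Y')\ge E(Y)\quad\text{for every finite } Y'\supset Y\text{ with } f(Y')\le f(Y)+3\ell .
\end{equation}
The empty complex also satisfies (\ref{minimal}). We show that (\ref{minimal}) implies that $Y$ is $\ell$-closed.

Let $Z$ and $z$ be as in Definition \ref{closeddef}. Push each midline of $z$ across one half of its square. This gives a closed path of length at most $2\ell$ in the $1$-skeleton, which bounds a diagram with at most $2\ell$ faces. Hence, modulo $2$, $z$ is the boundary of a set $c$ of quarters contained in at most $3\ell$ squares.

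Let $F$ be the set of squares not in $Y$ which contain a quarter of $c$. Call a side of a square of $F$ {\it touched} if one of its halves lies on a quarter of $c$ in that square. Since $z$ uses only whole midlines, the part of $c$ in a square of $F$ is the whole square, one half of it, or two opposite quarters. In each case at least three sides are touched.

Suppose that an edge not in $Y\cup Z$ is a touched side of a square of $F$. Its halves do not occur in $z$, so the touched half lies on a second quarter of $c$. This quarter is in another square, which cannot belong to $Y$ because the edge does not. So the edge is a touched side of at least two squares of $F$.

Let each square of $F$ pay $\frac12$ to each of its touched sides and $1$ to each untouched side. Every square pays at most $\frac52$, and every edge of $F$ not in $Y\cup Z$ receives at least $1$. Therefore
\[
E(Y\cup Z\cup F)\le E(Y)+e(Z)+\tfrac52|F|-(4-\beta)|F|=E(Y)+e(Z)-\eps|F| .
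\]
By (\ref{minimal}), $|F|\le e(Z)/\eps$. A midline outside $Y$ which is traversed an odd number of times lies in a square of $F$, and each square has two midlines.
\end{proof}

The count $\frac52$ in this proof is where the density $\frac38$ enters.

\subsection{From closed subcomplexes to straight paths}

Let $\A$ be the graph whose vertices are the edges of $X$ and whose edges are the midlines. A {\bf straight path} is a path in $\A$ without backtracking.

\begin{lemma}\label{straight}
There are $\lambda_0,c_0$, depending only on $d$, such that w.o.p. every straight path is a $(\lambda_0,c_0)$-quasigeodesic. In particular $\A$ is a forest.
\end{lemma}

\begin{proof}
Fix $T_0$ and assume that the empty complex is $3T_0$-closed. Taking $Z=\emptyset$ shows that $\A$ has no cycle of length at most $T_0$. So a straight path of length $t\le T_0$ is simple.

Let $r\le2t$ be the distance between the ends of such a path. Close it up by a geodesic, and let $Z$ consist of the at most $r+1$ edges which this geodesic uses. We get $t\le2(r+1)/\eps$. Thus straight paths are $T_0$-local quasigeodesics with constants independent of $T_0$, and it remains to choose $T_0$ by the local-to-global principle. A cycle in $\A$ would give a bounded infinite straight path, so there is none.
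\end{proof}

A {\bf branch} of a subcomplex $Y$ is a straight path which starts at an edge of $Y$ and whose first midline, if it has one, lies in a square not in $Y$.

\begin{lemma}\label{branches}
Assume the conclusion of Lemma \ref{straight}. Let $Y$ be a connected $(6T+2B)$-closed subcomplex with at most $B$ edges. Then:
\begin{enumerate}[a)]
\item a branch of length at most $2T$ never returns to an edge of $Y$;
\item a branch of length $t\le T$ ends at distance at least $\eps t/2-1$ from $Y$;
\item two branches of lengths $t,t'\le T$ which start at different edges end at distance at least $\eps(t+t')/2-1$ from each other.
\end{enumerate}
\end{lemma}

\begin{proof}
Branches are simple, as $\A$ is a forest. Any two points of the $1$-skeleton of $Y$ are joined in it by a path of length at most $B$. All closed paths below therefore have length at most $6T+2B$.

a) Stop the branch at its first return and close it up inside $Y$. The resulting path traverses the first midline exactly once. This contradicts Definition \ref{closeddef} with $Z=\emptyset$.

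b) By a), no midline of the branch lies in a square of $Y$. Let $r$ be the distance from its end to $Y$. Close it up by a shortest path to $Y$ followed by a path in $Y$. Taking for $Z$ the edges used by the shortest path, we get $t\le2(r+1)/\eps$.

c) The two branches are disjoint, since otherwise their union would contain a branch of length at most $2T$ returning to $Y$. Join their starting points inside $Y$ and their ends by a geodesic, of length $r$ say. As in b), we get $t+t'\le2(r+1)/\eps$.
\end{proof}

\subsection{From straight paths to tracks}

The following notion is a combinatorial version of Dunwoody's tracks \cite{dunwoody} in the presentation complex.

\begin{definition}
A {\bf track} is a finite graph $\T$ whose vertices are labelled by generators, with the following additional structure. The ends of edges at a vertex labelled $s$ are in a given bijection with the slots of $s$. The two ends of each edge occupy different slots $(r,i)$ and $(r,j)$ of the same relator. The edge is {\bf straight} if $j=i+2$.
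\end{definition}

A track lifts to a graph $\widetilde\T$. Its vertices are the pairs $(v,e)$, where $v$ is a vertex of $\T$ and $e$ is an edge of $X$ with the same label; we say that $(v,e)$ lies {\bf over} $e$. An edge of $\T$ from $v$ to $v'$ with slots $(r,i)$, $(r,j)$ has one lift for each square carrying $r$. This lift joins $(v,e)$ to $(v',e')$, where $e$ and $e'$ are the $i$-th and $j$-th sides of the square. The group $\Gamma$ acts freely on $\widetilde\T$ with quotient $\T$.

Let $W$ be a component of $\widetilde\T$, and let $n_W(e)$ be the number of its vertices over $e$. The lifts belonging to a given square pair off the vertices of $W$ over its sides. Hence $n_W$ is a cocycle modulo $2$. Since $X$ is simply connected, if $n_W$ takes an odd value then there is a unique wall which cuts exactly the edges with $n_W(e)$ odd. We call it {\bf the wall of $W$}.

The graph $\A/\Gamma$ is a track all of whose edges are straight, and so is each of its finite covers. Free groups are residually finite, so for every $T$ there is such a cover $\G$ with girth greater than $T+1$.

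Let $Y$ be as in Lemma \ref{branches}, with $T\ge1$. We build a track $\T(Y,T)$ which contains all the ways of cutting $Y$. Say that a set $U$ of vertices of $Y$ {\it cuts} an edge of $Y$ if it contains exactly one of its endpoints.

\begin{enumerate}[1.]
\item For each set $U$ and each edge $e$ of $Y$ cut by $U$, take a separate copy of $\G$. In it, {\bf mark} one vertex $v_{U,e}$ with the same label as $e$.
\item For each square $R$ of $Y$ with side $e$, delete the edge at $v_{U,e}$ in the slot determined by $R$ and $e$. This frees that slot. It also frees the opposite slot at a neighbouring vertex, which we call $u_{U,e,R}$.
\item Each $U$ cuts an even number of sides of each square $R$ of $Y$. Pair these sides arbitrarily. For each pair $e,e'$, join $v_{U,e}$ to $v_{U,e'}$ using the slots freed for $R$. We call these edges {\bf inner}.
\item Let $\{e,e^*\}$ be a pair of opposite sides of a square $R$ of $Y$. Each of them is cut by exactly half of all the sets $U$. Choose a bijection $U\mapsto U^*$ from the sets cutting $e$ to the sets cutting $e^*$, and join $u_{U,e,R}$ to $u_{U^*,e^*,R}$ using their freed slots. These two slots are opposite, so the new edge is straight.
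\end{enumerate}

Every slot is now occupied exactly once, so we have a track. We call the edges which are not inner {\bf outer}. They are all straight. We use the words marked, inner and outer for the lifts as well. A {\bf core} is a component of the subgraph of $\widetilde\T$ formed by the marked vertices and the inner edges.

\begin{lemma}\label{structure}
The track $\T=\T(Y,T)$ has the following properties.
\begin{enumerate}[a)]
\item A nontrivial path of outer edges without backtracking which joins marked vertices has length greater than $T$.
\item All vertices of a core have the form $(v_{U,e},ge)$ for one set $U$ and one $g\in\Gamma$. In particular they lie over distinct edges of $gY$.
\item A path of outer edges in $\widetilde\T$ without backtracking projects to a straight path. If it starts in a core as in b), then it projects to a branch of $gY$.
\end{enumerate}
\end{lemma}

\begin{proof}
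a) Such a path starts at some $v_{U,e}$ and stays in the corresponding copy of $\G$ until it reaches $v_{U,e}$ again or one of the vertices $u_{U,e,R}$. At that moment, after adding at most one deleted edge, it contains a cycle of $\G$. Its length is therefore at least the girth of $\G$ minus one.

b) The inner edge joining $v_{U,e}$ to $v_{U,e'}$ lifts to the edges joining $(v_{U,e},ge)$ to $(v_{U,e'},ge')$, for $g\in\Gamma$.

c) Different edges at a vertex occupy different slots, so the projection does not backtrack. At $(v_{U,e},ge)$ the slots corresponding to squares of $gY$ are all occupied by inner edges.
\end{proof}

\begin{lemma}\label{qg}
There are $\lambda_1',c_1'$ and $T_1$, depending only on $d$ and $B$, with the following property. For $T\ge T_1$, every shortest path in the lift of $\T(Y,T)$ projects to a $(\lambda_1',c_1')$-quasigeodesic in $X$.
\end{lemma}

\begin{proof}
Consecutive vertices of a path lie over sides of one square, so their images are at distance at most $2$. Consider a subpath of length $k\le T$. If it has only outer edges, then Lemma \ref{straight} applies to it.

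Otherwise, by Lemma \ref{structure} a), its inner edges form a single interval. This interval is a shortest path lying in a core. So it has length less than $B$, and its ends lie over distinct edges of a translate $gY$. The two remaining parts of the subpath project to branches of $gY$ starting at these edges. By Lemma \ref{branches} c), the images of the ends of the subpath are at distance at least $\eps(k-B)/2-1$.

The projection is thus a $T$-local quasigeodesic with constants depending only on $d$ and $B$. The local-to-global principle completes the proof.
\end{proof}

\subsection{Application to the square model}

We now choose the constants. Let $R_0$ be the stability constant for $(\lambda_0,c_0)$-quasigeodesics. Fix an odd number $L$ with
\begin{equation}\label{chooseL}
\eps L/16-1>R_0+2\delta .
\end{equation}
In particular $L>2\delta$. Take $B=B(d,L)$ from Lemma \ref{hull}, and then $\lambda_1',c_1',T_1$ from Lemma \ref{qg}. Let $R_1$ be the stability constant for $(\lambda_1',c_1')$-quasigeodesics, and fix $T\ge T_1$ with
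\begin{equation}\label{chooseT}
T/\lambda_1'-c_1'-B>R_1+2\delta .
\end{equation}
All these numbers depend only on $d$. So w.o.p. the conclusions of Lemma \ref{straight}, and of Lemma \ref{hull} with $\ell=6T+2B$, hold. We assume them from now on.

\begin{lemma}\label{once}
Let $\gamma$ be a geodesic of length $L$ with middle edge $e_0$. There are a track and a component $W$ of its lift such that:
\begin{enumerate}[a)]
\item the image of $W$ in $X$ is quasiconvex;
\item for every geodesic $\gamma'$ containing $\gamma$, exactly one vertex of $W$ lies over an edge of $\gamma'$, and this edge is $e_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,y$ be the ends of $\gamma$, and let $Y\supset\gamma$ be given by Lemma \ref{hull}. Let $U$ be the set of vertices of $Y$ which are closer to $x$ than to $y$. Since $L$ is odd and the $1$-skeleton is bipartite, no vertex is equidistant from $x$ and $y$. It follows that the midpoint of every edge cut by $U$ is equidistant from $x$ and $y$. The only such edge on $\gamma'$ is $e_0$.

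Let $W$ be the component of the lift of $\T(Y,T)$ which contains $(v_{U,e_0},e_0)$, and let $C$ be the core of this vertex. Part a) follows from Lemma \ref{qg} and stability. By Lemma \ref{structure} b), the only vertex of $C$ over $\gamma'$ is $(v_{U,e_0},e_0)$.

Suppose that a vertex of $W$ outside $C$ lies over an edge $z$ of $\gamma'$. Take a shortest path from $C$ to this vertex, and let $p_0,\dots,p_k=z$ be its projection. Then $p_0$ is an edge of $Y$ cut by $U$. Put $j=\min(k,T)$. By Lemma \ref{structure}, the sequence $p_0,\dots,p_j$ is a branch of $Y$. By Lemma \ref{qg} and (\ref{chooseT}),
\begin{equation}\label{far}
\dist(p_t,Y)>R_1+2\delta\qquad\text{for } T\le t\le k .
\end{equation}
Together with Lemma \ref{branches} a), this shows that $z$ is not an edge of $Y$. So $z$ lies on $\gamma'$ beyond one end of $\gamma$, say beyond $y$.

The point $y$ lies on a geodesic $[x,z]$, so it is within $\delta$ of $[x,p_0]$ or of $[p_0,z]$. The first case would give $\dist(x,p_0)\ge L+\dist(y,p_0)-2\delta$, which is impossible since $p_0$ is equidistant from $x$ and $y$. Hence $y$ is within $\delta$ of $[p_0,z]$. It follows that $y$ is within $2\delta$ of $[p_0,p_j]$, or else $k>T$ and $y$ is within $2\delta$ of $[p_T,p_k]$.

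The latter contradicts (\ref{far}) and stability. In the former case, Lemma \ref{straight} and stability give $t\le j$ with $\dist(y,p_t)\le R_0+2\delta$. On the other hand $\dist(y,p_0)\ge L/2$, so by Lemma \ref{branches} b)
\[
\dist(y,p_t)\ge\max\big(\eps t/2-1,\ L/2-2t\big)\ge\eps L/16-1 .
\]
Here the last inequality follows by considering the cases $t\ge L/8$ and $t<L/8$. This contradicts (\ref{chooseL}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
There are finitely many $\Gamma$-orbits of geodesics of length $L$. Apply Lemma \ref{once} to one representative of each orbit, and take all translates of the walls of the resulting components $W$. We check the hypotheses of Theorem \ref{sageev}.

The stabilizer $H$ of a component $W$ acts on $W$ with finite quotient, because the track is finite. The image of $W$ is quasiconvex, so $H$ is a quasiconvex subgroup. The edges cut by the wall of $W$ form a nonempty $H$-invariant subset of this image, so they fall into finitely many $H$-orbits. The stabilizer of the wall contains $H$ and acts freely on these edges. It therefore contains $H$ with finite index and is quasiconvex as well. This gives hypothesis a).

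A geodesic of length $m$ contains $\lfloor m/L\rfloor$ segments of length $L$ with no common edges. By Lemma \ref{once} b), each segment provides a wall which cuts the whole geodesic in exactly one edge, namely the middle edge of that segment. These walls are distinct and each separates the ends of the geodesic. This gives hypothesis b).

So $\Gamma$ is cubulated. The remaining assertions follow from \cite{agol} and \cite{haglund}.
\end{proof}

The two theorems do not decide what happens at $d=\frac38$ itself. Theorem \ref{strongA} shows that an extra factor of order $\sqrt{\log n}$ in the number of relators is enough for property (T). In the other direction, the constants of this section deteriorate as $d\to\frac38$, so our argument needs the number of relators to be smaller than $n^{3/2}$ by a power of $n$.

\end{document}
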